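\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Sharp gaps for minimal log discrepancies of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative form of the ACC for minimal log discrepancies of threefold pairs with hyperstandard coefficients, over the whole range of values. In particular, a minimal log discrepancy smaller than $p/q$ is at most $p/q-cq^{-8}$, where $c>0$ depends only on the coefficient set, and the exponent $8$ is optimal. For coefficients in $\frac1m\Zz$, we show that the largest minimal log discrepancy of a non-canonical threefold pair is exactly $1-1/\max\{13,m(2m+1)\}$, and we list all larger values.
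\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are complex and quasi-projective. We abbreviate the ascending and descending chain conditions to ACC and DCC.

For a pair $(X,B)$, let $\mld(X,B)$ be the infimum of the log discrepancies of exceptional divisors over $X$, and $\mld(X\ni x,B)$ the infimum over divisors with center $\bar x$. Shokurov conjectured that these minimal log discrepancies (mlds) satisfy the ACC when the dimension is fixed and the coefficients lie in a DCC set $\Gamma$. This is one of the two conjectures to which he reduced the termination of flips \cite{Sho04}. Han, Liu and Luo \cite[Theorem 1.1]{HLL22} proved that the numbers $\mld(X,B)$ of threefold pairs satisfy the ACC in $[1-\delta,+\infty)$, for an unspecified $\delta=\delta(\Gamma)>0$.

A set bounded from above satisfies the ACC exactly when it leaves a gap $(\alpha-\epsilon,\alpha)$ below every real number $\alpha$. This paper is about the size of these gaps. For a positive integer $m$, let
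$$\Phi_m:=\Big\{1-\frac{j}{ml}\ \Big|\ j,l\in\Zz,\ 0\le j\le m,\ l\ge1\Big\}.$$
Thus $\Phi_1$ is the set of standard coefficients, and every finite subset of $[0,1]\cap\Qq$ lies in some $\Phi_m$. Let $q_\alpha(Q)$ denote the least positive integer $q$ with $\lceil q\alpha\rceil-q\alpha\le 1/Q$.

\begin{thm}\label{thm:main}
For every positive integer $m$ there is a positive integer $Q_0$ with the following property. Let $\alpha$ be a real number, and put $Q_{j+1}:=Q_j^2\,q_\alpha(Q_j)$ for $j\geq0$. If $(X\ni x,B)$ is a threefold pair with coefficients in $\Phi_m$ and $\mld(X\ni x,B)<\alpha$, then
$$\mld(X\ni x,B)\le\alpha-\frac1{Q_3\,q_\alpha(Q_3)}.$$
\end{thm}

The point $x$ need not be closed, so the same holds for $\mld(X,B)$. For rational $\alpha$ we obtain a one-sided Liouville inequality with the best possible exponent.

\begin{cor}\label{cor:eight}
In Theorem \ref{thm:main}, if $p,q$ are positive integers and $\mld(X\ni x,B)<p/q$, then
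$$\frac pq-\mld(X\ni x,B)\ge\frac1{(Q_0q)^8}.$$
Conversely, for every $q$ there is a toric threefold $X$ with $0<\frac1q-\mld(X,0)<q^{-8}$.
\end{cor}

\noindent\textbf{The optimal gap below $1$}. Near $1$ we can give the exact answer. The next result is the sharp form of \cite[Theorems 1.1 and 6.1]{HLL22} for coefficients with a given denominator.

\begin{thm}\label{thm:sharp}
Let $m$ be a positive integer and $\delta_m:=1/\max\{13,m(2m+1)\}$. Let $\mathcal M_m$ be the set of all $\mld(X,B)$ with $\dim X=3$ and coefficients in $\frac1m\Zz\cap[0,1]$. Then
$$\mathcal M_m\cap[1-\delta_m,+\infty)=\{1-\delta_m\}\cup\Big\{1+\frac j{rm}\ \Big|\ j,r\in\Zz,\ 0\le j\le m,\ r\ge1\Big\}.$$
\end{thm}

For arbitrary real coefficients, the gap is controlled linearly by the canonical threshold.

\begin{thm}\label{thm:real}
Let $(X,B)$ be a non-canonical threefold pair such that $X$ is canonical and the non-zero coefficients of $B$ lie in $[\gamma,1]$, where $\gamma>0$. Then
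$$\mld(X,B)\le1-\frac\gamma4\big(1-\ct(X,0;B)\big).$$
\end{thm}

Let $\Gamma\subset[0,1]$ be a DCC set with least positive element $\gamma$. Let $1-\tau$ be the largest threefold canonical threshold below $1$ of a divisor with coefficients in $\Gamma$, which exists by \cite[Theorem 1.7]{HLL22}. By Theorem \ref{thm:real} and \cite{LX21}, no $\mld(X,B)$ then lies strictly between $1-\min\{\frac1{13},\frac{\gamma\tau}4\}$ and $1$.

\medskip

\noindent\textbf{Related results}. The ACC was proved for surfaces in \cite{Ale93} and for toric pairs in \cite{Bor97,Amb06}. In dimension three, besides \cite{HLL22}, it was proved for exceptionally non-canonical pairs \cite{HL22}, on smooth and on fixed threefolds \cite{Kwk23,Kwk24}, and on bounded families \cite{CL26}. Those statements are qualitative. For $B=0$, Jiang \cite{Jia21} found a gap below $1$, and Liu and Xiao \cite{LX21} showed that it equals $\frac1{13}$. We use their theorem in the proof of Theorem \ref{thm:sharp}. Liu and Luo \cite{LL22} treated the range above $\frac56$ for $B=0$.

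We do not prove the conjecture in dimension four or higher, and Theorem \ref{thm:main} does not cover arbitrary DCC sets. The constant $Q_0$ is not explicit: Lemma \ref{lem:limit} uses a compactness argument, which is unnecessary when $m=1$.

\medskip

\noindent\textbf{Sketch of the proof of Theorem \ref{thm:main}}. Cyclic covers and a terminal model reduce us to a finite quotient of a terminal pair on a smooth or cDV germ. A divisor computing the mld $a$ determines an element $g$ of the group. Valuations attached to $g^{k+1}$ have log discrepancy $(k+1)a$ modulo $\frac1m\Zz$. When $g^k$ is close to the identity in a suitable one-sided sense, we construct such a valuation with log discrepancy at most $a+\frac1{4m}$. If $a$ is too close to $\alpha$, the congruence forces this log discrepancy below $a$, which is impossible. The construction is a degeneration of spaces of twisted arcs (Lemma \ref{lem:transport}), and Section \ref{sec:bounded} controls its error. Although the germ has four coordinates, only three eigenvalues of $g$ need a fine approximation. This gives the exponent $2^3$.

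Twisted arcs are due to Denef--Loeser \cite{DL02} and Yasuda \cite{Yas04}. Nakamura and Shibata \cite{NS22} applied them to mlds of hyperquotient singularities, following \cite{EMY03}. Passing to a power of $g$ close to the identity is the idea behind the toric case \cite{Bor97,Amb06}, and our approximation scheme descends from Hensley's \cite{Hen83}. The use of generic limits for pairs with mld greater than $1$ follows Kawakita \cite{Kwk15}.

\section{Preliminaries}

Our terminology is that of \cite{KM98}, and $a(E,X,B)$ denotes the log discrepancy. Congruences are modulo $\Zz$ unless another modulus is given. For a vector $w$ we put $|w|:=\sum w_i$.

\subsection{Valuations} A \emph{valuation} of a function field means $v=c\ord_E$, where $E$ is a prime divisor on some model and $c\in\Qq_{>0}$. Its restriction to a subfield is again such a valuation, or is trivial. For a rational top form $\omega$, let $A_\omega(v):=c(1+\ord_E\omega)$. This number is unchanged under finite field extensions. We write $A_V(v)$ when $\omega$ generates $K_V$ at the center of $v$, and $A(v)$ when $V$ is an affine space.

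The \emph{Gauss extension} of $v$ from $K$ to $K(P)$ with value $\mu\in\Qq$ is $\sum a_iP^i\mapsto\min_i(v(a_i)+i\mu)$. Suppose that $L/K$ has transcendence degree one, $v$ is a valuation of $L$ which is non-trivial on $K$, $\omega$ is a top form of $K$, and $P\in L$ is transcendental over $K$. As logarithmic forms pull back to logarithmic forms,
\begin{equation}\label{eq:log}
A_{\omega\wedge dP/P}(v)\ge A_\omega(v|_K).
\end{equation}
Equality holds if $v|_{K(P)}$ is a Gauss extension. Such a $P$ exists: take a unit whose residue is transcendental over the residue field of $v|_K$.

Valuations centered at a normal closed point, and their log discrepancies, depend only on the completed germ. We therefore evaluate them on power series and make formal coordinate changes.

\subsection{Twisted valuations} Let $g$ be an automorphism of finite order of a variety $V$. A function or form $f$ is \emph{semi-invariant of weight} $\mu\in\Qq/\Zz$ if $g^*f=e^{2\pi i\mu}f$.

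\begin{defn}
A valuation $v$ of $\Cc(V)$ is \emph{$g$-twisted} if $v=\ord_t\circ\gamma$ for a $\Cc$-embedding $\gamma\colon\Cc(V)\to\kappa((t^{1/r}))$ under which $g^*$ becomes $t^\mu\mapsto e^{2\pi i\mu}t^\mu$. Here $\kappa\supset\Cc$ is a field and $r$ is a positive integer. We call $\gamma$ an \emph{arc} of $v$.
\end{defn}

\begin{lem}\label{lem:twisted}
\begin{enumerate}
\item If $v$ is $g$-twisted and the function $f$ and top form $\omega$ are semi-invariant, then $v(f)$ and $A_\omega(v)$ are congruent to their weights.
\item Non-trivial restrictions of twisted valuations to $g$-stable subfields are twisted. So are Gauss extensions by a semi-invariant $P$ with value congruent to its weight.
\item Let $\eta$ be a smooth point whose closure is fixed pointwise by $g$. A monomial valuation in semi-invariant regular parameters at $\eta$, with values congruent to their weights, is $g$-twisted.
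\item Let a finite group $G$ act faithfully on $V$, and let $E$ be a prime divisor over $V/G$. Every extension of $\ord_E$ to $\Cc(V)$ is $g$-twisted for some $g\in G$. Conversely, a valuation twisted by an element of $G$ restricts to a positive integer multiple of some $\ord_{E}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $c\ord_E$ is $g$-twisted, then $g$ acts trivially on the residue field of $E$ and by $e^{2\pi ic}$ on its conormal line. This gives (1) and the converse in (4). For (2) and (3), send each new variable of value $\mu$ to $ct^\mu$ with a new indeterminate $c$, using an invariant coefficient field in (3). In (4), the inertia group of the extension is cyclic, of order $r$ say, and we take its generator acting on the conormal line by $e^{2\pi i/r}$.
\end{proof}

\subsection{Gorenstein terminal singularities with an automorphism}

\begin{lem}\label{lem:forms}
Let $V\ni0$ be a Gorenstein terminal threefold germ with an automorphism $g$ of finite order. Formally, $V=\{F=0\}\subset\Aa^4$, where $g$ acts diagonally and $F$ is a semi-invariant polynomial. If $V$ is smooth, we may take $F$ to be an invariant coordinate. Otherwise we may take $F$ in one of the forms
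\begin{enumerate}
\item[(a)] $xy+f(z,u)$;
\item[(b)] $x^2+z^\nu y^2+yf_1(z,u)+f_2(z,u)$, with $\nu\in\{0,1\}$;
\item[(c)] $x^2+f(y,z,u)$, with $\lct_0(f)\ge\frac8{15}$.
\end{enumerate}
\end{lem}

\begin{proof}
A singular $V$ is an isolated cDV point \cite{Rei87}. Linearize $g$ and choose $F$ semi-invariant. Its quadratic part pairs the eigenspaces of $g$, and at most two eigenspaces are paired with themselves. So either we can split off $xy$ with $x,y$ semi-invariant, or the quadratic part is $x^2+y^2$ or $x^2$. The equivariant splitting lemma gives (a), or (b) with $\nu=0$, or $x^2+f$ with $\mult_0f=3$.

If the cubic part of $f$ is reduced or a cube, then a general plane section of $f$ has type $D_4$, $E_6$, $E_7$ or $E_8$ (see \cite{Mar96}). These have threshold at least $\frac8{15}$, which gives (c). Otherwise the cubic part is $y^2z$ with $y,z$ semi-invariant. Successive substitutions for $z$ remove all other multiples of $y^2$, which gives (b). Finally, we may truncate $F$ by finite determinacy, which is equivariant after averaging the trivializing vector field.
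\end{proof}

\section{Twisted arcs and inversion of adjunction}

In this section $g$ acts diagonally on $\Aa^N$, and all twisted valuations are centered at the origin.

\subsection{Changing the twist} Let $w\in\Qq_{>0}^N$ be congruent to the weights of the coordinates. Let $f_j$ be finitely many semi-invariant power series and $M_j$ real numbers, with $M_j\le0$ if $f_j(0)\ne0$. Put
$$C_w(f,M):=\{y\in\Cc[[t]]^N\mid\ord_tf_j(t^{w_1}y_1,\dots,t^{w_N}y_N)\ge M_j\text{ for all }j\}.$$
This set is defined by finitely many equations in the coefficients $y_{i,l}$ of $y$. They are homogeneous for the positive degrees $\deg y_{i,l}=w_i+l$. Hence every irreducible component contains $0$.

\begin{lem}\label{lem:arcs}
The number $|w|+\codim C_w(f,M)$ is the minimum of $A(v)$ over the $g$-twisted valuations with $v(x_i)\ge w_i$ and $v(f_j)\ge M_j$ for all $i,j$.
\end{lem}

\begin{proof}
Discard the monomials of $f_j$ of $w$-degree at least $M_j$. Put $x_i=s^{w_i}y_i$, so that each $f_j$ is a rational power of $s$ times a polynomial in $y,s$. Consider the arcs of $\Aa^{N+1}_{y,s}$ with $\ord s=1$ and $\ord f_j\ge M_j$. By reparametrization, this locus has codimension $1+\codim C_w(f,M)$. By \cite[\S2]{ELM04}, its codimension is also the minimum of $A(\tilde v)$ over the $\Zz$-valued valuations centered on $\Aa^{N+1}$ with $\tilde v(s)=1$ and $\tilde v(f_j)\ge M_j$.

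Such a $\tilde v$ has completion $\kappa((s))$, so it induces a $g$-twisted valuation $v$ of $\Cc(x)$. Since $dx\wedge ds/s=s^{|w|}dy\wedge ds/s$, inequality \eqref{eq:log} gives $A(v)\le|w|+A(\tilde v)-1$. Conversely, given $v$, its Gauss extension with $\tilde v(s)=1$ yields such a valuation of $\Cc(y,s)$, and equality holds.
\end{proof}

\begin{lem}\label{lem:transport}
Let $w\in(0,1]^N$ represent the weights of $g$, let $v$ be $g$-twisted, and let the $f_j$ be non-zero. Let $k$ be a positive integer, $0<\lambda<1$, and $d\equiv kw$ a vector with $d_i\ge-\lambda w_i$ for all $i$. Then there is a $g^{k+1}$-twisted valuation $v'$ with
$$A(v')\le A(v)+|d|\quad\text{and}\quad v'(f_j)\ge(1-\lambda)v(f_j)\text{ for all }j.$$
\end{lem}

\begin{proof}
Put $M_j:=v(f_j)$ and $w':=w+d$. Write $f_j=\sum c_{j,\beta}x^\beta$, and let $S_j$ be the set of exponents occurring in $f_j$ with $w\cdot\beta<M_j$. If $S_j\neq\emptyset$, let $\rho_j:=\min_{S_j}d\cdot\beta\ge-\lambda M_j$. By semi-invariance, $d\cdot\beta-\rho_j$ is a non-negative integer for $\beta\in S_j$. For $s\in\Cc$, let $Z_s\subset\Cc[[t]]^N$ be defined by
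$$\ord_t\sum_{\beta\in S_j}c_{j,\beta}\,t^{w\cdot\beta}(t+s)^{d\cdot\beta-\rho_j}y^\beta\ge M_j\quad\text{for all }j.$$
These sets form a closed family in a finite-dimensional jet space, and each contains $0$.

For $s\ne0$, the linear automorphism $y_i\mapsto(t+s)^{d_i}y_i$ takes $Z_s$ to $C_w(f,M)$. So $Z_s$ has codimension $\codim C_w(f,M)$ at $0$. By upper semicontinuity of the local fiber dimension, $\codim Z_0\le\codim C_w(f,M)$.

For $y\in Z_0$, the terms of $f_j(t^{w'}y)$ indexed by $S_j$ have a sum of order at least $M_j+\rho_j$. Every other term has order at least $w'\cdot\beta\ge(1-\lambda)M_j$. Thus $Z_0\subset C_{w'}(f,(1-\lambda)M)$. Now apply Lemma \ref{lem:arcs} to $w$ and to $w'$.
\end{proof}

\subsection{Hypersurfaces} Let $V=\{F=0\}\subset\Aa^4$ be canonical at $0$, where $F$ is an irreducible semi-invariant polynomial. The residue of $dx/F$ generates $K_V$. The next lemma is inversion of adjunction for a single twist; compare \cite{NS22}.

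\begin{lem}\label{lem:down}
Let $\tilde v$ be a $g$-twisted valuation on $\Aa^4$ and $h\neq0$ a semi-invariant power series. There is a $g$-twisted valuation $v$ on $V$ with $A_V(v)\le A(\tilde v)-\tilde v(F)$ and $v(h)\ge\tilde v(h)$.
\end{lem}

\begin{proof}
Let $w\in(0,1]^4$ represent the weights of $g$, and let $\mathfrak a:=(h)+\fm^l$ with $l\min w_i\ge\tilde v(h)$. Raising the required order of $F$ by one adds one equation to $C_w$. By Lemma \ref{lem:arcs}, for every $n\geq0$ there is therefore a $g$-twisted $v_n$ with
$$v_n(F)\ge\tilde v(F)+n,\qquad A(v_n)\le A(\tilde v)+n,\qquad v_n(\mathfrak a)\ge\tilde v(h).$$
Take an equivariant log resolution of $V$, $\mathfrak a$ and $\fm$ on which the translates of each exceptional divisor are equal or disjoint. At the center $\eta$ of $v_n$, choose semi-invariant regular parameters $z_i$ adapted to the exceptional divisors and the strict transform $V'$. Then
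$$A(v_n)-v_n(F)\ge\sum_i a(\{z_i=0\},\Aa^4,V)\,v_n(z_i).$$
The pair $(\Aa^4,V)$ is plt near $0$ by \cite[Theorem 5.50]{KM98}, so all the coefficients are at least $1$, except that of $V'$. Hence $v_n$ is bounded on the exceptional divisors. As $v_n(F)\to\infty$, we have $\eta\in V'$ for large $n$.

Let $v$ be the monomial valuation on $V'$ giving the remaining parameters the values $v_n(z_i)$. It is $g$-twisted by Lemma \ref{lem:twisted}(3). Its log discrepancy is the sum above, and it agrees with $v_n$ on $\mathfrak a$ and $\fm$.
\end{proof}

\begin{lem}\label{lem:up}
Let $v$ be a $g$-twisted valuation on $V$, with $J:=v(\partial_1F)<\infty$. Let $M>2J$ be congruent to the weight of $F$. There is a $g$-twisted $\tilde v$ on $\Aa^4$ with $\tilde v(F)=M$ and $A(\tilde v)=A_V(v)+M$, such that $\tilde v(P)$ and $v(P)$ agree for every power series $P$ for which one of them is less than $M-J$.
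\end{lem}

\begin{proof}
Let $c$ be an indeterminate. By Hensel's lemma, there is a unique way to change the first coordinate of an arc of $v$ by a series of order $M-J$ so that $F$ takes the value $ct^M$. By uniqueness, the new arc is equivariant. On $\Cc(x_2,x_3,x_4,F)$, over which $\Cc(x)$ is finite, it gives a Gauss extension of the restriction $\bar v$ of $v$ to $\Cc(x_2,x_3,x_4)$. So it defines a twisted valuation $\tilde v$, and $A(\tilde v)=A(\bar v)+M-J=A_V(v)+M$.
\end{proof}

\section{Uniform boundedness of twisted valuations}\label{sec:bounded}

Fix a positive integer $m$. Twisted valuations are again centered at the origin.

\begin{defn}
A \emph{local model} consists of $V=\{F=0\}$ and $g$ as in Lemma \ref{lem:forms}, and a semi-invariant power series $h$, such that the function
$$\phi(v):=A_V(v)-\tfrac1mv(h)$$
satisfies $\phi(\ord_E)>1$ for every prime divisor $E$ over $V\ni0$. For valuations on $\Aa^4$ we put $\tilde\phi(\tilde v):=A(\tilde v)-\tilde v(F)-\frac1m\tilde v(h)$. We let $\theta_{ij}:=(\partial_jF)\partial_i-(\partial_iF)\partial_j$.
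\end{defn}

\begin{lem}\label{lem:limit}
There is $\eta>0$, depending only on $m$, such that every $g$-twisted valuation $v$ on a local model satisfies
$$\phi(v)\ge\eta\min\{v(\theta_{ij}^lh)\mid 1\le i<j\le4,\ 0\le l\le m\}.$$
\end{lem}

\begin{proof}
Let $\mathfrak b$ be the ideal generated by $F$ and these $\theta_{ij}^lh$. By Lemma \ref{lem:up} with $M\gg0$, it suffices to find $\eta$ such that $Fh^{1/m}\mathfrak b^\eta$ is always lc. Suppose that there are local models for which $F_nh_n^{1/m}\mathfrak b_n^{1/n}$ is not lc. Let $\hat F,\hat h\in K[[x_1,\dots,x_4]]$ be a generic limit of $F_n,h_n$, and define $\hat{\mathfrak b}$ from them in the same way.

We use two standard properties of generic limits \cite{Kol08,dFEM10,Kwk15}. First, a divisor over the closed point of the limit specializes, for infinitely many $n$, to a divisor over $0$ with the same discrepancy and with the same orders up to any given bound. Second, the lc thresholds converge along a subsequence to that of the limit. By the ACC for lc thresholds, the second property shows that $\hat F\hat h^{1/m}\hat{\mathfrak b}^\eta$ is not lc for any rational $\eta>0$.

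By Lemma \ref{lem:down} for the trivial automorphism, $\tilde\phi(\ord_E)>1$ for every $E$ over $\Aa^4\ni0$. So, by the first property, $\hat F$ and $\hat h$ are non-zero and all divisors over the closed point have log discrepancy greater than $1$ with respect to $\hat F\hat h^{1/m}$. This pair is thus lc, and it has an lc center $Z$ on which $\hat{\mathfrak b}$ vanishes. Clearly $\dim Z\ne0$. Also $\dim Z\neq3$, as both $\hat F$ and $\hat h$ vanish on $Z$.

Suppose that $\dim Z=1$. By the MMP over excellent $\Qq$-schemes \cite{LM22}, there is a crepant model with effective boundary which contains an lc place $E$ with center $Z$. A generic point of the closed fiber of $E\to Z$ has codimension two in this model and lies on a boundary component of coefficient one. The mld at such a point is at most $1$, a contradiction.

Suppose that $\dim Z=2$. Since $\mult_Z\hat F+\frac1m\mult_Z\hat h\le2$, we can choose regular parameters $\hat F,P$ at the generic point of $Z$. By adjunction, $\hat h$ is a unit times $P^l$ modulo $\hat F$, with $l\le m$. By the Jacobian criterion, some $\theta_{ij}P$ is a unit. As $\theta_{ij}\hat F=0$, the element $\theta_{ij}^l\hat h$ of $\hat{\mathfrak b}$ is then a unit, a contradiction.
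\end{proof}

\begin{lem}\label{lem:flow}
There is $C_1>0$, depending only on $m$, with the following property. If $v$ is a $g$-twisted valuation on a local model and $\phi(v)\le3$, then there is a $g$-twisted $v'$ with $\phi(v')\le\phi(v)$ and $v'(h)\le C_1$.
\end{lem}

\begin{proof}
Put $R:=3/\eta$ and $C_1:=R+m(R+1)$. After renumbering, Lemma \ref{lem:limit} gives $v(\theta^{l_0}h)\le R$ for $\theta=\theta_{12}$ and some $l_0\le m$. We may assume that $l_0>0$, so that $\theta\ne0$ on $V$. Let $v_0$ be the restriction of $v$ to $\Cc(x_3,x_4)$, and let $\omega$ be the residue of $dx/F$. As $dx_3\wedge dx_4\wedge dP=\pm(\theta P)\omega$, inequality \eqref{eq:log} and its case of equality give
\begin{equation}\label{eq:norm}
\mu_0:=A_V(v)-A(v_0)=\max_{P}\big(v(P)-v(\theta P)\big).
\end{equation}
In particular $v(\theta^lh)\ge v(h)-l\mu_0$. If $\mu_0\le R$, we can take $v'=v$.

Otherwise choose $\mu\in(R,R+1]$ with $\mu\equiv\mu_0$, so that $\mu\le\mu_0$. Let $\gamma$ be an arc of $v$ and $c$ an indeterminate. For regular functions $P$ on $V$, put
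$$\gamma'(P):=\sum_{l\ge0}\gamma(\theta^lP)\frac{(ct^\mu)^l}{l!}.$$
This is an injective ring homomorphism. It is equivariant because $\theta$ has weight $-\mu_0$. The function $v':=\ord_t\circ\gamma'$ is given by $v'(P)=\min_l(v(\theta^lP)+l\mu)$, and is centered at $0$.

We check that $v'$ is divisorial. The images of $\gamma$ and $\gamma'$ share $\Cc(x_3,x_4)$, so they generate a field of transcendence degree at most $4$. If $\theta P\ne0$, the leading coefficient of $\gamma'(P)-\gamma(P)$ is a non-constant polynomial in $c$. So the residue field of $\ord_t$ on this field has transcendence degree at least $3$. Hence $\ord_t$ is divisorial there, and so is its restriction $v'$.

Now $v'$ restricts to $v_0$, and $v'(\theta P)\ge v'(P)-\mu$. Formula \eqref{eq:norm} for $v'$ gives $A_V(v')\le A_V(v)-(\mu_0-\mu)$. Since $\mu>R$, the minimum defining $v'(h)$ is attained at some $l\le l_0$. Therefore
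$$v(h)-m(\mu_0-\mu)\le v'(h)\le R+m\mu\le C_1,$$
and $\phi(v')\le\phi(v)$.
\end{proof}

\begin{prop}\label{prop:bounded}
There is $C_2>0$, depending only on $m$, with the following property. If $v$ is a $g$-twisted valuation on a local model and $\phi(v)\le3$, then there is a $g$-twisted $\tilde v$ on $\Aa^4$ with $\tilde\phi(\tilde v)\le\phi(v)$ and $\tilde v(F)+\tilde v(h)\le C_2$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:flow} we may assume that $v(h)\le C_1$, so that $A_V(v)\le C_1+3$. If some partial derivative of $F$ has bounded order $J$, we apply Lemma \ref{lem:up} with $2J+C_1<M\le2J+C_1+1$. This settles the smooth case. It also settles form (c): if $\bar v$ is the restriction to $\Cc(y,z,u)$, then
$$A_V(v)=A(\bar v)-v(x)\ge\tfrac8{15}v(f)-v(x)=\tfrac1{15}v(x).$$
In the other cases, let $v_0$ be the restriction of $v$ to $\Cc(z,u)$.

\medskip

\noindent\textbf{Form (a)}. We may assume that $v(x),v(y)>C_1+1$. Let $\tilde v$ be the Gauss extension of $v_0$ giving $x,y$ values in $(C_1,C_1+1]$ congruent to their weights. Then $\tilde v(h)=v(h)$ and $\tilde v(F)=\tilde v(x)+\tilde v(y)$. By \eqref{eq:log}, $A(\tilde v)-\tilde v(F)=A(v_0)\le A_V(v)$.

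\medskip

\noindent\textbf{Form (b)}. Put $y':=\partial_yF/(2z^\nu)$ and $\zeta:=\nu v(z)/2$. Then $F=x^2+z^\nu y'^2+\Delta$ with $\Delta\in\Cc(z,u)$. By \eqref{eq:log} for $P=y'$ and for $P=x$,
$$A_V(v)\ge A(v_0)+v(y')-v(x),\qquad A_V(v)\ge A(v_0)+v(x)-v(y')-2\zeta.$$
Thus $A_V(v)\ge A(v_0)-\zeta\ge\zeta$, and $\zeta$ is bounded. We may therefore assume that $v(x),v(y')>C_1+3+\zeta$. Choose $\rho\equiv v(y')$ in $(C_1+1,C_1+2]$, and $\xi\equiv v(x)$ with $|\xi-\rho-\zeta|\le\frac12$. Let $\tilde v$ be the Gauss extension of $v_0$ with $\tilde v(x)=\xi$ and $\tilde v(y')=\rho$.

Its arc differs from that of $v$ only in orders greater than $C_1$, so it is centered at $0$ and $\tilde v(h)=v(h)$. Also $\tilde v(F)=2\min\{\xi,\rho+\zeta\}$, since $v_0(\Delta)$ is larger than this number. Hence
$$A(\tilde v)-\tilde v(F)=A(v_0)-\zeta+|\xi-\rho-\zeta|\le A_V(v)+\tfrac12.$$
By Lemma \ref{lem:twisted}(1) the left side is congruent to $A_V(v)$, so it is at most $A_V(v)$.
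\end{proof}

\section{Gaps below real numbers}

\subsection{Return times}

\begin{defn}
Let $\mu_1,\mu_2,\mu_3\in(0,1]$, let $\xi$ be real, and let $\lambda>0$. A positive integer $k$ is a \emph{$\lambda$-return time} for $(\mu_1,\mu_2,\mu_3;\xi)$ if $k\xi$ is within $\lambda$ of an integer, and there are $\tau\in[0,\lambda]$ and $d_i\equiv k\mu_i$ with
$$|d_i-\min\{k\mu_i,\tau\}|\le\lambda\mu_i\qquad(i=1,2,3).$$
In particular $-\lambda\mu_i\le d_i\le2\lambda$.
\end{defn}

\begin{prop}\label{prop:return}
There is a positive integer $L$, depending only on $m$, with the following property. Let $v$ be a $g$-twisted valuation centered at the origin of a local model, with $\phi(v)\le3$. Then there is $(\mu_1,\mu_2,\mu_3;\xi)$ such that, for each of its $\frac1L$-return times $k$, some $g^{k+1}$-twisted valuation $v'$ centered at $0$ satisfies $\phi(v')\le\phi(v)+\frac1{4m}$.
\end{prop}

\begin{proof}
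Put $\lambda_0:=\frac1{32m}$. Choose $\lambda=1/L<\lambda_0/2$ with $7\lambda+C_2\lambda/\lambda_0\le\frac1{4m}$. Let $w\in(0,1]^4$ represent the weights of $g$. By Lemma \ref{lem:down}, it suffices to find a $g^{k+1}$-twisted valuation on $\Aa^4$ with $\tilde\phi\le\phi(v)+\frac1{4m}$.

\medskip

\noindent\textbf{Case 1}. Some $w_i$ is at least $\lambda_0$. This includes the case where $V$ is smooth. Let $\xi$ be this weight and $\mu_1,\mu_2,\mu_3$ the others. A return time gives $d\equiv kw$ with $d_i\ge-(\lambda/\lambda_0)w_i$ for all $i$, and $|d|\le7\lambda$. Apply Lemma \ref{lem:transport} to $F,h$ and the valuation of Proposition \ref{prop:bounded}. This increases $\tilde\phi$ by at most $7\lambda+C_2\lambda/\lambda_0$.

\medskip

In the remaining cases all $w_i<\lambda_0$. As $\phi(v)>0$, a monomial valuation suffices once we find a positive vector $w'\equiv(k+1)w$ with $|w'|-w'(F)\le\frac1{4m}$. Here $w'(F)$ is the weighted order.

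\medskip

\noindent\textbf{Case 2}. $F$ has form (a), say with $w_x\le w_y$. Take $(w_x,w_z,w_u;0)$, and put $w'_i:=w_i+d_i$ for $i=x,z,u$. An exponent $\beta$ of $f$ has $w\cdot\beta\equiv w_x+w_y$, hence $w\cdot\beta\ge2w_x$. Therefore
$$w'\cdot\beta\ge2(1-\lambda)w_x+\min\{2kw_x,\tau\}>(1+\lambda)w_x+\min\{kw_x,\tau\}\ge w'_x.$$
So $w'_y:=w'(f)-w'_x$ is positive, and it is congruent to $(k+1)w_y$. We get $|w'|-w'(F)=w'_z+w'_u\le2\lambda_0+4\lambda<\frac1{4m}$.

\medskip

\noindent\textbf{Case 3}. $F$ has form (b) or (c). Take $(w_y,w_z,w_u;w_x)$, and put $w'_i:=w_i+d_i$ for $i=y,z,u$. Let $w'_x\in(0,1]$ be congruent to $(k+1)w_x$. Then $w'_x\le\lambda_0+\lambda$ or $w'_x\ge1-\lambda$. In the second case $w'(F)\ge2w'_x-1$, because $w'(F)$ is positive and congruent to $2w'_x$. In both cases $w'_x-w'(F)\le\lambda_0+\lambda$, so $|w'|-w'(F)\le4\lambda_0+7\lambda<\frac1{4m}$.
\end{proof}

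\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C:=\max\{L^2,4m\}$ and $Q_0:=C^2$. Put $K_j:=Q_jq_\alpha(Q_j)/C$, an increasing sequence of integers. We may assume that $(X,B)$ is lc. Suppose that
$$0<\epsilon:=\alpha-\mld(X\ni x,B)<\frac1{CK_3}.$$

\noindent\textbf{Step 1}. We reduce to a local model. Take a $\Qq$-factorial dlt modification, and replace $x$ by the center of a divisor computing the mld. Then replace each coefficient $1$ by $1-\frac1n$. The new mld tends to the old one from above as $n\to\infty$. So we may assume that $(X,B)$ is klt.

Let $V_0\to X$ be the cyclic cover, with group $G$, associated with the torsion $\Qq$-divisor $m(K_X+B)$ near $x$. Let $K_{V_0}+B_0$ be the pullback of $K_X+B$. Over a component with coefficient $1-\frac j{ml}$ the ramification index is $l/\gcd(j,l)$. Thus $B_0\ge0$, and $m(K_{V_0}+B_0)$ is Cartier. Take a $G$-equivariant crepant model $(V_1,B_1)$ of $(V_0,B_0)$ which is terminal and $G\Qq$-factorial, with $B_1\geq0$ \cite{BCHM10,Pro21}. Its quotient $(X_1,B')$ is a crepant klt model of $(X,B)$.

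Let $Z\subset X_1$ be the center of a divisor computing the mld, and $p$ a general closed point of $Z$. By \cite[Proposition 2.1]{Amb99},
$$a:=\mld(X_1\ni p,B')=\mld(X\ni x,B)+\dim Z,$$
and $a\le3$ by \cite[Theorem 0.1]{Amb99}. As $q_\alpha$ depends only on $\alpha$ modulo $\Zz$, we may assume that $a=\alpha-\epsilon$.

Let $V\ni0$ be the index one cover of $V_1$ at a point over $p$. The stabilizer of this point lifts, so the germ $X_1\ni p$ is a quotient of $V\ni0$ by a finite group. The germ $V$ is Gorenstein terminal. The pullback of $B_1$ is $\frac1m\Div(h)$ for some $h$, and it defines a terminal pair. By Lemma \ref{lem:twisted}(4), we obtain a local model $(V,g,h)$ and a $g$-twisted valuation $v$ centered at $0$ with $\phi(v)=a$. Moreover, every $g^{k+1}$-twisted $v'$ centered at $0$ satisfies
\begin{equation}\label{eq:congruence}
\phi(v')\ge a\quad\text{and}\quad\phi(v')\in(k+1)a+\tfrac1m\Zz,
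\end{equation}
by parts (4) and (1) of that lemma.

\medskip

\noindent\textbf{Step 2}. We find a return time. Let $\lambda:=1/L$, and take $(\mu_1,\mu_2,\mu_3;\xi)$ from Proposition \ref{prop:return}. Order them so that $\mu_1\ge\mu_2\ge\mu_3>\mu_4:=0$. Let $j\in\{0,1,2,3\}$ be least with $K_j\mu_{j+1}\le\lambda$. Put $q:=q_\alpha(Q_j)$ and $P:=L\prod_{i=1}^jL^2K_{i-1}$. Since $Q_{i+1}=CK_iQ_i$, we have $P\le Q_j/C$.

By the pigeonhole principle, there is $k=k'q$ with $1\le k'\le P$ such that
$$\|k\xi\|\le\lambda,\qquad\|k(\mu_i-\mu_{j+1})\|\le\frac1{L^2K_{i-1}}<\lambda\mu_i\quad(1\le i\le j).$$
Here $\|\cdot\|$ is the distance to $\Zz$. As $k\le K_j$, the integer $k$ is a $\lambda$-return time, with $\tau=k\mu_{j+1}$ and with $d_i=k\mu_i$ for $i>j$. By the choice of $q$, we have $k\alpha\equiv-\rho$ for some $\rho\in[0,1/C]$.

\medskip

\noindent\textbf{Step 3}. Proposition \ref{prop:return} gives $v'$ with $\phi(v')\le a+\frac1{4m}$. By \eqref{eq:congruence}, the number $\phi(v')-a$ lies in $[0,\frac1{4m}]$ and equals $-(\rho+k\epsilon)$ modulo $\frac1m\Zz$. But $0<\rho+k\epsilon<\frac2C\le\frac1{2m}$, a contradiction.
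\end{proof}

\subsection{Proof of Corollary \ref{cor:eight}}

\begin{proof}[Proof of Corollary \ref{cor:eight}]
For $\alpha=p/q$ we have $q_\alpha\le q$, hence $qQ_{j+1}\le(qQ_j)^2$ and $qQ_3\le(qQ_0)^8$.

For the converse, let $(s_1,s_2,s_3):=(q+1,q^2+1,q^4+2q)$ and $r_q:=s_1s_2s_3+1>q^7$. Read indices modulo $3$, and put $\ell_i(x):=s_ix_i+x_{i+1}$. Let $X$ be the toric variety of the positive octant in the lattice $\{x\mid\ell_i(x)\in\Zz\text{ for all }i\}$. The standard basis vectors are primitive, so the log discrepancy function is $\sum x_i$. One checks that
$$\sum_ix_i=\sum_ic_i\ell_i(x),\qquad c_i=\frac{s_{i+1}s_{i+2}-s_{i+1}+1}{r_q}>0.$$
A lattice point of the octant off the axes has $\ell_i\ge1$ for all $i$. Equality holds at the interior point with $x_i=(s_{i+1}s_{i+2}-s_{i+2}+1)/r_q$. Hence
\[\mld(X,0)=c_1+c_2+c_3=\frac{(q^3+2)(q+1)(q^2+1)}{r_q}=\frac1q-\frac1{qr_q}.\qedhere\]
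\end{proof}

\section{The optimal gap below 1}

\subsection{Crepant divisors}

\begin{lem}\label{lem:crepant}
Let $X$ be a canonical threefold and $D\ge0$ a $\Qq$-Cartier Weil divisor. Suppose that some exceptional divisor $E$ with $a(E,X,0)=1$ has $\mult_ED>0$. Then some such $E$ has $\mult_ED\ge\frac13$.
\end{lem}

\begin{proof}
We may assume that $d:=\mult_ED<\frac13$. Near a point of the center of $E$, take an abelian cover, \'etale in codimension one, on which $K_X$ has a semi-invariant generator and $D$ has a semi-invariant equation $h$. Let $V$ be an equivariant crepant terminal model of the cover; it is Gorenstein. An extension of $\ord_E$ is $g$-twisted for some $g$, which fixes its center on $V$ pointwise.

Choose $k$ with $kd\in[\frac13,\frac23]$, and let $g':=g^k$. If $v$ is centered on $V$ and twisted by $g'$ or $g'^{-1}$, then $A_V(v)$ is a positive integer and $v(h)\equiv\pm kd$. If $A_V(v)=1$, then $v$ restricts to $\ord_{E'}$ with $a(E',X,0)=1$ and $\mult_{E'}D\ge\frac13$. This multiplicity is not an integer, so $E'$ is exceptional. It is therefore enough to find valuations $v^\pm$, twisted by $g'^{\pm1}$, with $A_V(v^+)+A_V(v^-)\le3$.

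If $g'$ fixes a smooth point, take the monomial valuations given by the weights of $g'^{\pm1}$ in $[0,1)$. Otherwise $g'$ has an isolated fixed point, at which we write $V=\{F=0\}\subset\Aa^4$. Let $w^\pm\in(0,1]^4$ represent the weights of $g'^{\pm1}$. At most one coordinate is invariant.

If none is, then $|w^+|+|w^-|=4$ and $w^+(F)+w^-(F)\ge1$. If one is, then $F$ does not vanish on its axis, so $F$ is invariant. In that case $|w^+|+|w^-|=5$ and $w^+(F)+w^-(F)\ge2$. Lemma \ref{lem:down} gives $v^\pm$ in both cases.
\end{proof}

\subsection{Terminal points}\label{sub:terminal}

At a terminal threefold point $p\in X$ of index $r$, every $\Qq$-Cartier Weil divisor is defined by a semi-invariant function on the index one cover \cite[Lemma 5.1]{Kaw88}. If $r\ge5$, then by \cite{Mor85,Rei87} the germ is
$$V/\tfrac1r(b,-b,1,0),\qquad V=\{xy=f(z^r,u)\},$$
where $0<b<r$ and $\gcd(b,r)=1$. We may take $f$ to be a polynomial, and $n:=\ord f(0,u)$ is finite. The case $n=1$ is that of a cyclic quotient singularity.

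The generator $dx\wedge dz\wedge du/x$ of $K_V$ has weight $1/r$. So if $v$ extends the valuation of a divisor over $p$ with log discrepancy $1+j/r$, and $h$ has weight $l/r$, then $v(h)\equiv lj/r$.

For $0<j<r$, let $n_j$ be the order of $f$ for the weights $(j/r,1)$ on $(z,u)$. It is an integer with $\min\{n,j\}\le n_j\le n$. For $s\equiv bj/r$ with $0<s<n_j$, let $v_{j,s}$ be the monomial valuation with values $(s,j/r,1)$ on $(x,z,u)$. Such an $s$ always exists, and $v_{j,s}(y)=n_j-s$. This valuation defines a prime divisor over $p$ with log discrepancy $1+j/r$. We expand functions on $V$ in monomials not divisible by $xy$. Then $v_{j,s}$ of a function is the least value of its monomials.

Conversely, every divisor over $p$ with log discrepancy less than $2$ is some $v_{j,s}$. Indeed, $A_V(v)=v(z)+v(u)+A_\omega(v)$ for the invariant form $\omega=dx\wedge dz\wedge du/(xzu)$. Here $v(u)\ge1$ and $A_\omega(v)\ge0$ are integers. So $v(u)=1$ and $A_\omega(v)=0$, and the latter means that $v$ is monomial.

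\begin{prop}\label{prop:terminal}
Let $X$ be a $\Qq$-factorial terminal threefold and $(X,B)$ a non-canonical lc pair with $mB$ integral. Then $\mld(X,B)\le1-\delta_m$.
\end{prop}

\begin{proof}
Let $E$ compute $\mld(X,B)$, and let $r$ be the index of $X$ at the generic point $p$ of its center. Then $\mld(X,B)=1-\frac e{rm}$ for a positive integer $e$. As $\frac1{4m}\ge\delta_m$, we may assume that $r\ge5$. Suppose that $r>e(2m+1)$; in particular $r>2m+e$ and $r\ge2m+2$.

Use the notation above. Let $mB$ be defined by $h$, of weight $l/r$ with $1\le l\le r$. Note that $h(0)=0$. Every divisor over $p$, with valuation $v$ and $A_V(v)=1+j/r$, satisfies
\begin{equation}\label{eq:star}
rv(h)\le mj+e,\qquad rv(h)\equiv lj\pmod r,
\end{equation}
and the inequality is an equality for $E$.

\medskip

\noindent\textbf{Step 1}. We have $l\le m-1$. Suppose that $l=m+i$ with $i\ge1$, and let $j:=\lfloor r/l\rfloor$. Then $rv_{j,s}(h)\ge lj$, so $e\ge ij$. Also $r\le(j+1)l-1$. Hence
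$$e(2m+1)-r\ge m(2ij-j-1)-(i-1)\ge(2m-1)(i-1)\ge0,$$
a contradiction. If $l=m$, then \eqref{eq:star} for $E$ gives $r\mid e$, which is also impossible.

\medskip

\noindent\textbf{Step 2}. The monomial $z^l$ does not occur in $h$. Suppose that it does. For general $c$, the surface $S:=\{u=cz^r\}\subset V$ is given by $xy=z^{ri}\cdot(\text{unit})$ with $i\ge1$. For the weights $(ri/2,ri/2,1)$, the initial form of $h|_S$ is a multiple of $z^l$, as $l<r/2$. The toric pair $(\{xy=z^{ri}\},\frac lm\Div z)$ is lc. By semicontinuity and inversion of adjunction, $(V,S+\frac1m\Div h)$ is lc at $0$. As $u-cz^r$ is invariant, it has order at least $1$ along $E$. So $a(E,X,B)\ge1$, a contradiction.

\medskip

\noindent\textbf{Step 3}. Since $2m+e<r$, relation \eqref{eq:star} gives
\begin{equation}\label{eq:small}
v(h)=lj/r<1\quad\text{whenever }j\le2.
\end{equation}
Suppose that $n=1$. Choose $t<1$ with $\mld(X\ni p,tB)=1$. There is a divisorial contraction from a terminal threefold whose exceptional divisor $E'$ lies over $p$ and has $a(E',X,tB)=1$ \cite[\S2.7]{HLL22}. Over a cyclic quotient point of index $r$, such a contraction has discrepancy $1/r$ \cite{Kaw96}. Then \eqref{eq:small} gives $tl=m$, which is false. Thus $n\ge2$.

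By \eqref{eq:small} for $v_{1,s}$ and Step 2, after possibly exchanging $x$ and $y$, the series $h$ contains a monomial $x^{a}z^{c}$ with $a\ge1$ and $ab+c=l$. In particular $b\le l<r/2$.

Next apply \eqref{eq:small} to $v_{2,s}$ with $s=1+2b/r<n_2$. A monomial of $h$ of value $2l/r$ must be $y^{a'}z^{c'}$ with $a'\ge1$, and $y$ must have value $1-2b/r$. So $a'(r-2b)+2c'=2l$. As $c'-a'b\equiv l\pmod r$, the integer $a'$ is even. Therefore
\begin{equation}\label{eq:b}
r\le2b+l\le3l.
\end{equation}
It follows that $e=1$, $b>r/4$, $a=1$, and $c=l-b$.

\medskip

\noindent\textbf{Step 4}. We have $n=2$. Otherwise $v:=v_{3,s}$ exists for $s=1+3b/r$. We claim that every monomial of $h$ has value greater than $3l/r$.

A monomial $x^{i_1}z^{i_2}u^{i_3}$ has value $i_1+i_3+3(i_1b+i_2)/r$, where $i_1b+i_2\ge l$, and it is not $z^l$. For a monomial $y^{i_1}z^{i_2}u^{i_3}$ with $i_1\ge1$, write $i_2-i_1b=l-ir$. Then $ir<(i_1+1)r/2$, so $2i\le i_1$. Its value is at least $2i_1-3i+3l/r>3l/r$. This proves the claim.

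By the congruence in \eqref{eq:star} and by \eqref{eq:b}, $rv(h)\ge r+3l\ge2r>3m+1$. This contradicts the inequality in \eqref{eq:star}.

\medskip

\noindent\textbf{Step 5}. Let $v$ be the valuation of $E$, with $A_V(v)=1+j/r$.

Suppose that $j<r$, so that $v=v_{j,s}$ with $s<2$. By \eqref{eq:star}, $r$ divides $(m-l)j+1$. As $m-l\le r/6-1$ by \eqref{eq:b}, we get $j>6$ and $bj/r>1$. Since $s\equiv bj/r$, it follows that $s\le bj/r$. Then $rv(h)\le rs+cj\le lj$, contrary to the equality in \eqref{eq:star}.

Suppose that $j\ge r$. Give $(x,y,z,u)$ the weights $(2,2,1,2)$. Then $V$ degenerates to $\{xy=u^2\}=\Aa^3/\frac12(1,1,0)$, up to scaling $u$. The initial form of $h$ pulls back to a non-zero form on $\Aa^3$ of degree at most $c+2$. By semicontinuity, $\lct_0(V;h)\ge1/(c+2)$. But $2c\le3l-r\le m-5$ by \eqref{eq:b} and Step 1. Hence
$$a(E,X,B)\ge A_V(v)\Big(1-\frac{c+2}m\Big)>\frac12A_V(v)\ge1,$$
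a contradiction.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:sharp} and \ref{thm:real}}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\mld(X,B)>1-\delta_m$. The pair is plt, so after a small modification we may assume that $X$ is $\Qq$-factorial. A non-canonical $\Qq$-Gorenstein threefold has mld at most $\frac{12}{13}$ \cite[Theorem 1.4]{LX21}. So $X$ is canonical.

By Lemma \ref{lem:crepant} for $mB$, and since $\frac1{3m}\ge\delta_m$, the divisor $B$ has multiplicity zero along all crepant exceptional divisors of $X$. Proposition \ref{prop:terminal}, applied on a $\Qq$-factorial terminalization, now shows that $\mld(X,B)\ge1$.

If $\mld(X,B)>1$, then $X$ is terminal. Let $r$ be its index at the generic point of the center of a divisor computing the mld. The mld lies in $\frac1{rm}\Zz$. It is at most $1+\frac1r$, by \cite{Kaw92} if $r\ge2$ and by blowing up a curve if $r=1$. So it has the stated form.

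It remains to realize the values. The toric pair $\big(\frac1r(1,-1,1),(1-\frac jm)\{x_3=0\}\big)$ has mld $1+\frac j{rm}$. The case $q=1$ in the proof of Corollary \ref{cor:eight} gives $\frac{12}{13}$.

Finally, let $r:=2m+1$, $X:=\frac1r(1,m+1,m)$ and $B:=\frac1m\{x_2=0\}$. The lattice points of the open unit cube with first coordinates $2i/r$ and $(2i+1)/r$ have log discrepancies
$$1+\frac{i(2m-1)}{rm}\quad\text{and}\quad1+\frac{i(2m-1)-1}{rm},$$
respectively. Adding a non-negative integer vector does not decrease these values, and integer points off the axes have value at least $1$. So $\mld(X,B)=1-\frac1{m(2m+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
We may assume that $(X,B)$ is lc and $X$ is $\Qq$-factorial. If a component of $B$ has positive multiplicity along a crepant exceptional divisor of $X$, then Lemma \ref{lem:crepant} gives $\mld(X,B)\le1-\gamma/3$. Otherwise we may pass to a terminalization and assume that $X$ is terminal.

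Let $t:=\ct(X,0;B)<1$, and choose an exceptional $E$ with $a(E,X,tB)=1$. Then $a(E,X,B)=1-(1-t)\mult_EB$, so we are done if $\mult_EB\ge\gamma/4$.

If not, every component of $B$ has multiplicity less than $\frac14$ along $E$, and $E$ has discrepancy $j/r<\frac14$ over a point of index $r\ge5$. By the congruence in Subsection \ref{sub:terminal}, every component has at least twice that multiplicity along $v_{2j,s}$. The discrepancy is exactly doubled, so this divisor is also crepant for $(X,tB)$. Replace $E$ by it and repeat. The process stops because $j$ doubles each time.
\end{proof}

In the last example of the proof of Theorem \ref{thm:sharp}, $\gamma=\frac1m$ and $\ct(X,0;B)=\frac m{m+1}$. So the constant $\frac14$ in Theorem \ref{thm:real} cannot be replaced by any number greater than $\frac12$.

\section{Questions and conjectures}

Corollary \ref{cor:eight} fixes the order of the gap, but not its exact value. The examples in its proof suggest an answer, which for $q=1$ is the theorem of \cite{LX21}.

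\begin{ques}
Let $r_q=(q+1)(q^2+1)(q^4+2q)+1$. Is $\frac1q-\frac1{qr_q}$ the largest value below $\frac1q$ of $\mld(X,0)$ for threefolds $X$?
\end{ques}

Lemma \ref{lem:transport} holds in every dimension, and the approximation scheme of Section 5 with $n$ variables gives the exponent $2^n$. In higher dimensions we lack the reduction to hypersurfaces, as well as the bounds of Section \ref{sec:bounded}.

\begin{ques}
In dimension $n$, with coefficients in $\Phi_m$, is every mld smaller than $p/q$ at most $p/q-c(n,m)\,q^{-2^n}$ for some $c(n,m)>0$?
\end{ques}

\begin{thebibliography}{BCHM10}

\bibitem[Ale93]{Ale93} V. Alexeev, \emph{Two two-dimensional terminations}, Duke Math. J. 69 (1993).

\bibitem[Amb99]{Amb99} F. Ambro, \emph{On minimal log discrepancies}, Math. Res. Lett. 6 (1999).

\bibitem[Amb06]{Amb06} F. Ambro, \emph{The set of toric minimal log discrepancies}, Cent. Eur. J. Math. 4 (2006).

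\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bor97]{Bor97} A. Borisov, \emph{Minimal discrepancies of toric singularities}, Manuscripta Math. 92 (1997).

\bibitem[CL26]{CL26} W. Chen, K.-H. S. Lin, \emph{On the ACC for minimal log discrepancies for bounded generalized sub-pairs}, arXiv:2609.20515.

\bibitem[dFEM10]{dFEM10} T. de Fernex, L. Ein, M. Musta\c{t}\u{a}, \emph{Shokurov's ACC conjecture for log canonical thresholds on smooth varieties}, Duke Math. J. 152 (2010).

\bibitem[DL02]{DL02} J. Denef, F. Loeser, \emph{Motivic integration, quotient singularities and the McKay correspondence}, Compositio Math. 131 (2002).

\bibitem[ELM04]{ELM04} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004).

\bibitem[EMY03]{EMY03} L. Ein, M. Musta\c{t}\u{a}, T. Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. 153 (2003).

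\bibitem[HL22]{HL22} J. Han, J. Liu, \emph{On termination of flips and exceptionally non-canonical singularities}, arXiv:2209.13122.

\bibitem[HLL22]{HLL22} J. Han, J. Liu, Y. Luo, \emph{ACC for minimal log discrepancies of terminal threefolds}, arXiv:2202.05287.

\bibitem[Hen83]{Hen83} D. Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. 105 (1983).

\bibitem[Jia21]{Jia21} C. Jiang, \emph{A gap theorem for minimal log discrepancies of noncanonical singularities in dimension three}, J. Algebraic Geom. 30 (2021).

\bibitem[Kwk15]{Kwk15} M. Kawakita, \emph{A connectedness theorem over the spectrum of a formal power series ring}, Internat. J. Math. 26 (2015).

\bibitem[Kwk23]{Kwk23} M. Kawakita, \emph{Minimal log discrepancies on smooth threefolds}, arXiv:2312.13599.

\bibitem[Kwk24]{Kwk24} M. Kawakita, \emph{Minimal log discrepancies on a fixed threefold}, arXiv:2412.03006.

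\bibitem[Kaw88]{Kaw88} Y. Kawamata, \emph{Crepant blowing-up of $3$-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. 127 (1988).

\bibitem[Kaw92]{Kaw92} Y. Kawamata, \emph{The minimal discrepancy of a $3$-fold terminal singularity}, appendix to V. V. Shokurov, \emph{$3$-fold log flips}, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).

\bibitem[Kaw96]{Kaw96} Y. Kawamata, \emph{Divisorial contractions to $3$-dimensional terminal quotient singularities}, in Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996.

\bibitem[Kol08]{Kol08} J. Koll\'ar, \emph{Which powers of holomorphic functions are integrable?}, arXiv:0805.0756.

\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[LL22]{LL22} J. Liu, Y. Luo, \emph{Second largest accumulation point of minimal log discrepancy of threefolds}, arXiv:2207.04610.

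\bibitem[LX21]{LX21} J. Liu, L. Xiao, \emph{An optimal gap of minimal log discrepancies for threefold non-canonical singularities}, J. Pure Appl. Algebra 225 (2021).

\bibitem[LM22]{LM22} S. Lyu, T. Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732.

\bibitem[Mar96]{Mar96} D. Markushevich, \emph{Minimal discrepancy for a terminal cDV singularity is $1$}, J. Math. Sci. Univ. Tokyo 3 (1996).

\bibitem[Mor85]{Mor85} S. Mori, \emph{On $3$-dimensional terminal singularities}, Nagoya Math. J. 98 (1985).

\bibitem[NS22]{NS22} Y. Nakamura, K. Shibata, \emph{Inversion of adjunction for quotient singularities}, Algebr. Geom. 9 (2022).

\bibitem[Pro21]{Pro21} Yu. Prokhorov, \emph{Equivariant minimal model program}, Russian Math. Surveys 76 (2021).

\bibitem[Rei87]{Rei87} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46 (1987).

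\bibitem[Sho04]{Sho04} V. V. Shokurov, \emph{Letters of a bi-rationalist V: Mld's and termination of log flips}, Proc. Steklov Inst. Math. 246 (2004).

\bibitem[Yas04]{Yas04} T. Yasuda, \emph{Twisted jets, motivic measures and orbifold cohomology}, Compos. Math. 140 (2004).

\end{thebibliography}

\end{document}
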